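\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=4pt}
\title{Existence of incompressible jet flows over a sharp-crested weir}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The flow over a sharp-crested weir is a plane asymmetric jet under gravity. It has two free boundaries, it passes from subcritical to supercritical speed, and its discharge must be selected so that the reservoir is at rest far upstream. Such flows have been computed since the 1920s, but to our knowledge their existence has not been proved. We prove existence for a reservoir of infinite depth and for every head, whenever the upstream face of the weir is a regular curve with inclination between $30^\circ$ and $90^\circ$. This includes the classical vertical plate. The surface descends strictly, the jet is asymptotically parabolic, and the discharge coefficient lies between two absolute constants. The proof continues the squared surface speed analytically through the fluid by Lewy's differential equation. We show that the imaginary part of the continued function keeps its sign along a homotopy of approximate problems. This sign excludes waves and stagnation points, and it supplies the a priori estimates for a degree argument.
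\end{abstract}

\section{Introduction}

\subsection{Background and the weir problem}

In a free-streamline problem, some constants of the flow have to be found together with the fluid domain; see \cite{BZ} for the classical theory. For a weightless jet from a plane asymmetric nozzle, these constants are the speed on the free boundaries and the final direction. Alt, Caffarelli and Friedman \cite{ACF} proved that they can be chosen so that both free boundaries leave the nozzle at its endpoints. Cheng, Du and Wang \cite{CDW} proved uniqueness for a given speed, and Cheng and Gu \cite{CG} have recently shown that the speed is unique as well. For the nozzles in \cite{CG}, the weightless problem is thus settled.

Much less is known under gravity. Carter \cite{Carter1,Carter2} treated a jet with one free boundary falling through a slot. Alt, Caffarelli and Friedman \cite{ACFg} extended their variational method to heavy jets, and found that in the asymmetric case the fit conditions cannot always be met. Cheng, Du and Xin \cite{CDX} constructed asymmetric heavy jets that impinge on a plate, and raised the well-posedness of freely falling asymmetric jets as a further question. In these works the liquid leaves an opening between prescribed walls.

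A classical asymmetric heavy jet of a different kind is the flow over a weir. Water stands in a reservoir at a height $h$ above the sharp crest of a wall, spills over the crest, and falls freely. By Poleni's law, which is used to measure the flow in open channels, the discharge per unit width is
\begin{equation}\label{poleni}
Q=C\sqrt g\,h^{3/2}.
\end{equation}
Dimensional analysis gives this formula for a very high plane weir, provided that a steady flow exists. Lauck \cite{Lauck} calculated the flow in 1925, and heavy jets are among the nonlinear problems discussed in von K\'arm\'an's Gibbs lecture \cite{Karman}. The computations of Vanden-Broeck and Keller \cite{VK} indicate that the head and the geometry determine the discharge. See \cite{DT,MBSV} for later numerical work. We know of no existence proof for a prescribed sharp-crested weir.

The difficulty comes from the reservoir. The flow there is subcritical, and its surface supports gravity waves whose length tends to zero upstream. The comparison principles behind the variational and sliding methods therefore fail. Moreover, the discharge has to be chosen so that no wave appears. Transitions from subcritical to supercritical flow of small amplitude can be studied by center manifold methods \cite{Mielke}, but the deep plane weir has no small parameter.

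In this paper we prove that the flow over a deep weir exists, for a class of curved faces that contains the vertical plate. The proof rests on a sign property of the analytic continuation of the surface speed, described in Subsection~\ref{sec-idea}.

\subsection{Mathematical formulation and the main result}

\paragraph{The weir.}
Gravity $g>0$ acts in the negative $y$-direction, and we identify $(x,y)$ with $x+iy$. The crest is the origin. The upstream face of the weir is the curve
\[
N=\Bigl\{-\int_0^l e^{i\Theta(t)}\,dt:\ l\ge0\Bigr\},
\]
so that $\Theta(l)$ is its inclination at arc length $l$ below the crest. We assume:
\begin{enumerate}[label=(N\arabic*)]
\item $\pi/6\le\Theta(l)\le\pi/2$ for all $l\ge0$.
\item $\Theta$ is Lipschitz continuous, and $(1+l)\Theta'(l)$ is bounded.
\end{enumerate}
The vertical plate corresponds to $\Theta\equiv\pi/2$.

\paragraph{The stream function.}
The flow is steady, incompressible and irrotational, with unit density. Its velocity is $(\psi_y,-\psi_x)$ for a harmonic function $\psi$. If the liquid at rest stands at the level $y=h$, then the pressure in excess of the atmospheric pressure is $g(h-y)-|\nabla\psi|^2/2$.

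\begin{definition}[Weir flow]\label{def-weir}
A weir flow with head $h>0$ and discharge $Q>0$ is a triple $(\psi,\Gamma_1,\Gamma_2)$ with the following properties.
\begin{enumerate}[label=(W\arabic*)]
\item The free boundaries are smooth graphs
\[
\Gamma_1=\{y=Y_1(x):x\in\R\},\qquad \Gamma_2=\{y=Y_2(x):x>0\}.
\]
The curve $\Gamma_2$ starts at the crest, and $N\cup\Gamma_2$ is a $C^1$ curve lying strictly below $\Gamma_1$. The domain between these two curves is denoted by $\Omega$.
\item The function $\psi\in C^1(\overline\Omega)$ satisfies
\[
\left\{
\begin{aligned}
&\Delta\psi=0,\quad 0<\psi<Q&&\text{in }\Omega,\\
&\psi=Q\ \text{ on }\Gamma_1,\qquad \psi=0&&\text{on }N\cup\Gamma_2,\\
&|\nabla\psi|^2=2g(h-y)&&\text{on }\Gamma_1\cup\Gamma_2.
\end{aligned}
\right.
\]
\item The reservoir is at rest at infinity: $Y_1\to h$ and $Y_1'\to0$ as $x\to-\infty$, and $\nabla\psi\to0$ at infinity in $\overline\Omega\cap\{x\le0\}$. The jet falls: $Y_i\to-\infty$ and $Y_i'\to-\infty$ as $x\to+\infty$, for $i=1,2$.
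\end{enumerate}
\end{definition}

\paragraph{Main result.}

\begin{theorem}\label{thm-main}
Let the face $N$ satisfy \textup{(N1)--(N2)}. For every head $h>0$ there is a discharge $Q>0$, and for every discharge $Q>0$ there is a head $h>0$, for which a weir flow exists. This flow has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Y_1'<0$ on $\R$, $\psi_y>0$ in $\Omega\cup\Gamma_1\cup\Gamma_2$, and $\nabla\psi\ne0$ in $\overline\Omega$.
\item There is an absolute constant $C_0$, independent of the face, such that
\[
C_0^{-1}\sqrt g\,h^{3/2}\le Q\le C_0\sqrt g\,h^{3/2}.
\]
\item There is $U>0$ such that $\psi_y\to U$ uniformly and $Y_i(x)/x^2\to-g/(2U^2)$ as $x\to+\infty$.
\item If the face is plane, then the pressure in $\Omega$ is above atmospheric and $Y_2''<0$.
\end{enumerate}
\end{theorem}

\begin{remark}
A plane face is invariant under dilations. Rescaling one solution therefore gives weir flows for all heads, and they satisfy \eqref{poleni} exactly.
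\end{remark}

\begin{remark}
We do not prove that the head determines the discharge uniquely. Reservoirs of finite depth and faces flatter than $30^\circ$ are also not covered.
\end{remark}

\subsection{Strategy of the proof}\label{sec-idea}

We use the complex potential $w$ as the independent variable. It ranges over a strip $S$ whose upper edge is the real axis. Let $\zeta(w)$ be the complex velocity, and let $\mu$ be the dimensionless gravity. Lewy \cite{Lewy1,Lewy2} observed that Bernoulli's condition extends off a free surface as an ordinary differential equation in the complex domain. For the continuation $K$ of $|\zeta|^2$ from the upper surface, it reads
\begin{equation}\label{lewy0}
K'=i\mu\Bigl(\frac1\zeta-\frac\zeta K\Bigr).
\end{equation}
In general $K$ exists only near the surface, because it has a branch point wherever it vanishes. We look for flows for which
\begin{equation}\label{sign}
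K\text{ is holomorphic in the whole strip }S,\qquad \Im K<0\ \text{ in }S.
\end{equation}
By the Hopf lemma, the surface speed of such a flow increases strictly, so that there are no waves. The advantage of \eqref{sign} over monotonicity of the surface is that it can only be lost on the \emph{lower} edge of $S$. There we can use what is known about the flow. On the face, the bound $\Theta\ge\pi/6$ makes the ray $\arg K=-\pi/3$ a barrier for \eqref{lewy0}. On the lower free boundary, $|\zeta|^2$ is a second solution of \eqref{lewy0}, with which $K$ can be compared. The proof has two stages.

\paragraph{Stage 1.} We solve approximate problems.

We make the face vertical at great depth, replace the far part of the lower free boundary by a wall, and add a term $2cK$ with $c>0$ to \eqref{lewy0}. The unknowns are the arguments of $K$ and $\zeta$ on the lower edge. The absence of waves becomes a linear integral constraint on them (Section~\ref{sec-strip}). In Section~\ref{sec-est} we derive a priori estimates from \eqref{sign}. In Section~\ref{sec-degree} we start from the explicit flow $\zeta=e^w$, for which $c=1$, and show by degree theory that there are solutions with $c$ arbitrarily small.

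\paragraph{Stage 2.} We pass to the limit.

In Section~\ref{sec-limit} we remove the modifications. We prove that the pressures on the two free boundaries agree, that the flow moves strictly to the right, and that the jet is asymptotically parabolic.

The use of degree theory for free streamlines is due to Leray \cite{Leray}, and the preservation of a sign along a continuum of solutions is familiar from Rabinowitz \cite{Rab}. Continuation beyond the fluid has been used for Stokes waves, in particular by Plotnikov and Toland \cite{PT} in their proof of convexity, and in the study of branch cuts in \cite{Tanveer,DLK}.

\section{The potential strip and the continuation of the speed}\label{sec-strip}

Let $S=\{w=\xi+i\eta:-\pi/2<\eta<0\}$, with upper edge $\T_1$ and lower edge $\T_2$. For a function $f$ on $\overline S$ we write
\[
f_1(\xi)=f(\xi),\qquad f_2(\xi)=f(\xi-i\pi/2).
\]
The edge $\T_1$ will correspond to $\Gamma_1$, and the parts $\xi\le0$ and $\xi>0$ of $\T_2$ to $N$ and $\Gamma_2$. We set
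\[
\zeta=u-iv=qe^{-i\theta},\qquad \tau=\log q,\qquad z=x+iy=\int_{-i\pi/2}^w\frac{dw}{\zeta}.
\]
These quantities are dimensionless, and
\[
\theta_\eta=-\tau_\xi,\qquad\theta_\xi=\tau_\eta,\qquad x_\xi=y_\eta=\frac{\cos\theta}q,\qquad y_\xi=\frac{\sin\theta}q .
\]
On a free streamline, Bernoulli's law $(q^2)_\xi=-2\mu y_\xi$ is equivalent to
\begin{equation}\label{bern}
\theta_\eta=\mu q^{-3}\sin\theta .
\end{equation}
The physical flow is recovered by multiplying lengths by a factor $\Lambda$ and velocities by $(g\Lambda/\mu)^{1/2}$. This gives
\begin{equation}\label{scale}
h=\frac{\Lambda q_2(0)^2}{2\mu},\qquad Q=\frac\pi2\Bigl(\frac{g\Lambda^3}{\mu}\Bigr)^{1/2},\qquad
\frac{Q}{\sqrt g\,h^{3/2}}=\frac{\sqrt2\,\pi\mu}{q_2(0)^3}.
\end{equation}
From now on $\Lambda$ is \emph{defined} by the first of these relations if $h$ is prescribed, and by the second if $Q$ is prescribed. The condition on the face is
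\begin{equation}\label{face}
\theta_2(\xi)=\Theta(\Lambda\ell(\xi))\quad\text{for }\xi\le0,\qquad\text{where }\ell(\xi)=\int_\xi^0q_2^{-1}\,d\sigma .
\end{equation}

We next parametrize $K$ and $\zeta$ by their arguments on $\T_2$. Let $\omega(\xi)=e^{3\xi/2}$ for $\xi\le0$ and $\omega(\xi)=(1+\xi)^{-2}$ for $\xi\ge0$. Fix a smooth function $\chi$ equal to $0$ for $\xi\le0$ and to $1$ for $\xi\ge1$. Let $X$ be the Banach space of real functions $f$ on $\R$ that have a limit $f_\infty$ at $+\infty$ and finite norm
\[
\|f\|=|f_\infty|+\sup_{\xi\in\R}\ \omega(\xi)^{-1}\|f-f_\infty\chi\|_{C^{1/4}([\xi,\xi+1])}.
\]
For $b,\vartheta\in X$, define holomorphic functions $K$, $r$ and $\zeta$ in $S$ by
\begin{equation}\label{repr}
\begin{aligned}
\log K&=2w-\frac2\pi\int_\R b(\sigma)\Bigl(\frac1{1+e^{2(\sigma-w)}}-\frac1{1+e^{2\sigma}}\Bigr)d\sigma,\\
\log r&=V[b-2\vartheta],\qquad V[f]=\frac i\pi\int_\R\frac{f(\sigma)\,d\sigma}{\cosh(w-\sigma)},\\
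2\log\zeta&=\log K-\log r .
\end{aligned}
\end{equation}
These are Schwarz integrals. By Privalov's theorem they are locally $C^{1/4}$ in $\overline S$. They extend holomorphically across $\T_1$, their imaginary parts are bounded, and
\[
K=q^2\ \text{ on }\T_1,\qquad K(0)=1,\qquad \beta:=-\arg K_2=\pi-b,\qquad \theta_2=\frac\pi2-\vartheta .
\]
On $\T_1$, the formulas \eqref{repr} give
\begin{equation}\label{top}
\tau_1'(\xi)=\frac1{2\pi}\int_\R\frac{\beta(\sigma)\,d\sigma}{\cosh^2(\xi-\sigma)},\qquad
\theta_1(\xi)=\frac1{2\pi}\int_\R\frac{(2\theta_2-\beta)(\sigma)\,d\sigma}{\cosh(\xi-\sigma)} .
\end{equation}
We put
\[
c=1-\frac{b_\infty}\pi,\qquad J=\int_\R(b-2\vartheta)e^{-\xi}\,d\xi,\qquad k=\mu q_1^{-3}.
\]
Subtracting from the kernels in \eqref{repr} their leading terms at the two ends, we obtain, uniformly in $\overline S$,
\begin{equation}\label{ends}
\begin{aligned}
\log K&=2w+a_0+O(e^{3\xi/2}),&\log r&=\tfrac{2i}\pi Je^w+O(e^{3\xi/2})&&\text{for }\xi\le0,\\
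\log K&=2cw+O(1),&\log r&=O(1)&&\text{for }\xi\ge0.
\end{aligned}
\end{equation}
Here $a_0$ is real, and $|a_0|$, $|J|$ and the implied constants are at most $C(\|b\|+\|\vartheta\|)$.

The next proposition reduces Lewy's equation to one real equation on $\T_2$ and one constraint.

\begin{proposition}\label{prop-lewy}
Let $b,\vartheta\in X$ and $\mu,c>0$. Suppose that $J=0$ and that
\begin{equation}\label{bode}
b'=F:=\frac{\mu q_2}{|K_2|^2}\sin(2b-\vartheta)-\frac{\mu}{q_2|K_2|}\sin(b+\vartheta)\qquad\text{on }\R .
\end{equation}
Then $K\in C^1(\overline S)$ and
\begin{equation}\label{lewy}
K'=2cK+i\mu\Bigl(\frac1\zeta-\frac\zeta K\Bigr)\qquad\text{in }\overline S .
\end{equation}
In particular,
\begin{equation}\label{toplaw}
\tau_1'=c-k\sin\theta_1 .
\end{equation}
\end{proposition}

\begin{proof}
Let
\[
\mathcal R=i\mu\Bigl(\frac1{\zeta K}-\frac\zeta{K^2}\Bigr)=i\mu\zeta^{-3}(r^{-1}-r^{-2}).
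\]
On $\T_1$ we have $\mathcal R=-2k\sin\theta_1$, and on $\T_2$ we have $\Im\mathcal R=F$. By \eqref{ends} and $J=0$, we have $\mathcal R=O(e^{-3\xi/2})$ for $\xi\le0$ and $\mathcal R=O(e^{-3c\xi})$ for $\xi\ge0$. Consider the harmonic function
\[
G=\Im\Bigl(\log K-2cw-\int_0^w\mathcal R\,dw\Bigr)=\arg K-2c\eta-\Im\int_\xi^{w}\mathcal R\,dw .
\]
It vanishes on $\T_1$. By \eqref{bode} it is constant on $\T_2$, and the constant is zero because $\beta\to\pi c$ as $\xi\to+\infty$. Since $G=O(e^{3|\xi|/2})$, Lemma~\ref{lem-max} gives $G\equiv0$. Hence $K'/K=2c+\mathcal R$.
\end{proof}

We will regard \eqref{bode} as a scalar differential equation for $b$ with given continuous coefficients. Its right side is Lipschitz in $b$, so the usual comparison theorem applies.

We can now state the approximate problems. For an integer $n\ge5$ let
\[
\chi_n(\xi)=\min\{1,(\xi+n+1)^+\},\qquad \Pi_n(\theta)=\min\bigl\{2,\bigl(2-n(\theta+\pi/2)\bigr)^+\bigr\}.
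\]
The penalty $\Pi_n$ vanishes for $\theta\ge-\pi/2+2/n$, and in particular for $\theta\ge-\pi/4$.

\begin{definition}\label{def-approx}
Let $0\le s\le1$ and $\mu>0$. A solution of $P(n,s,\mu)$ is a pair $(b,\vartheta)\in X\times X$ with $c>0$ that satisfies $J=0$, equation \eqref{bode}, and
\begin{equation}\label{lower}
\left\{
\begin{aligned}
&\theta=\tfrac\pi2-s\chi_n\bigl(\tfrac\pi2-\Theta(\Lambda\ell)\bigr)&&\text{on }\T_2\cap\{\xi\le0\},\\
&\theta_\eta=\mu q^{-3}\sin\theta-\Pi_n(\theta)&&\text{on }\T_2\cap\{0<\xi<sn\},\\
&\theta=\tfrac\pi2-\tfrac{3\pi}4s&&\text{on }\T_2\cap\{\xi\ge sn\}.
\end{aligned}
\right.
\end{equation}
The solution is \emph{admissible} if $0\le\beta\le\pi$ and $|\theta_2|\le\pi/2$.
\end{definition}

The Neumann datum in \eqref{lower} is H\"older continuous, so $\log\zeta$ is $C^1$ up to $\T_2\cap\{0<\xi<sn\}$. For $s=0$ we have $\vartheta=0$, and then $J=0$ and $b\ge0$ force $b=0$. Thus $P(n,0,\mu)$ has exactly one admissible solution, namely $\zeta=e^w$, $K=e^{2w}$, $c=1$.

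\section{The a priori estimates for admissible solutions}\label{sec-est}

Throughout this section, $(b,\vartheta)$ is an admissible solution of $P(n,s,\mu)$. No constant depends on $n$, $s$ or the solution. We begin with the consequences of the maximum principle.

\begin{lemma}\label{lem-signs}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $-\pi\le\theta\le\pi/2$ and $-\pi<\arg K<0$ in $S$.
\item $\beta>\pi/3$ for $\xi\le0$. Moreover,
\begin{equation}\label{growth}
\tfrac16(1-\tanh\xi)\le\tau_1'(\xi)\le1,\qquad c+\mu\ge\tfrac16 .
\end{equation}
\item $\theta_2\ge-\pi/2+1/n$. If $s>0$, then $\theta_2<\pi/2$ for $\xi>0$.
\item If $s>0$, then $c<1$.
\item Fix $0\le\varphi\in C_c^\infty(0,1)$ with integral one. There is an absolute constant $C$ such that
\[
\Bigl|\int(\tau_2-\tau_1)(\xi+\sigma)\varphi(\sigma)\,d\sigma\Bigr|\le C\qquad\text{for all }\xi .
\]
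In particular, every unit interval contains a point at which $|\tau_2-\tau_1|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) follows from \eqref{top} and the maximum principle.

(ii) For $\xi\le0$ we have $0\le\vartheta\le\pi/3$. At $b=2\pi/3$, the right side of \eqref{bode} is a negative multiple of $\sin(\pi/3-\vartheta)\ge0$. Thus $2\pi/3$ is a supersolution. Since $b\to0$ at $-\infty$, we get $b<2\pi/3$ on $(-\infty,0]$. The bounds for $\tau_1'$ follow from \eqref{top}. By \eqref{toplaw} and $q_1(0)=1$, we have $1/6\le\tau_1'(0)\le c+\mu$.

(iii) Suppose that $\min\theta_2<-\pi/4$. The minimum is then attained at some $\xi_0\in(0,sn)$. The $\eta$-derivative of $\theta+\eta+\pi/2$ on $\T_1$ is $1-\tau_1'\ge0$. By Lemma~\ref{lem-max}, this function is at least $\theta_2(\xi_0)$ in $S$. Hence $\theta_\eta\ge-1$ at the minimum point, and \eqref{lower} gives $\Pi_n(\theta_2(\xi_0))\le1$. This is the first assertion. If $\theta_2=\pi/2$ at a point of $(0,sn)$, then $\theta_\eta\le0$ there by (i), contrary to \eqref{lower}.

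(iv) If $c=1$, then $\tau_1'\le c$, and \eqref{toplaw} gives $\sin\theta_1\ge0$ everywhere. But \eqref{top} shows that
\begin{equation}\label{thetainf}
\theta_1(\xi)\to\frac{b_\infty}2-\frac{3\pi}4s\qquad\text{as }\xi\to+\infty,
\end{equation}
and this limit lies in $(-\pi,0)$.

(v) It suffices to note that $\frac d{d\eta}\int\tau\varphi=\int\theta_\xi\varphi=-\int\theta\varphi'$ is bounded.
\end{proof}

The next lemma is the main step in preserving \eqref{sign}. We write $m=-\Im K_2\ge0$.

\begin{lemma}\label{lem-touch}
Let $s=1$. Then $\beta>0$ on $\R$. If $0<\xi_1<\xi_2<n$ and $\Pi_n(\theta_2)=0$ on $[\xi_1,\xi_2]$, then
\begin{equation}\label{rotation}
\mu\int_{\xi_1}^{\xi_2}\frac{\cos\theta_2}{q_2}\,d\xi\le
\pi q_2(\xi_1)^2+m(\xi_1)+\int_{\xi_1}^{\xi_2}\bigl(\pi|(q_2^2)'|+2cm\bigr)\,d\xi .
\end{equation}
\end{lemma}

\begin{proof}
In this proof all functions are evaluated on $\T_2$. Let $\delta=K-q^2$. On the part of $(0,n)$ where the penalty vanishes, we have $(q^2)'=i\mu(1/\zeta-\zeta/q^2)$. Subtracting this from \eqref{lewy} gives
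\begin{equation}\label{delta}
\delta'=\Bigl(2c+\frac{i\mu\zeta}{Kq^2}\Bigr)\delta+2cq^2 .
\end{equation}

Suppose that $\beta(\xi_0)=0$. Then $\xi_0>0$ by Lemma~\ref{lem-signs}(ii). At this point $K>0$, and $\Im K$ attains its maximum over $\overline S$. Hence $\Im K'=0$, and the Hopf lemma gives $\Re K'=\partial_\eta\Im K<0$. On the other hand, \eqref{lewy} gives
\[
\Re K'=2cK-\mu\Bigl(\frac1q+\frac qK\Bigr)\sin\theta,\qquad
\Im K'=\mu\Bigl(\frac1q-\frac qK\Bigr)\cos\theta
\]
at $\xi_0$. The first identity forces $\theta>0$. So $\xi_0<n$, equation \eqref{delta} holds near $\xi_0$, and $\cos\theta>0$ by Lemma~\ref{lem-signs}(iii). The second identity then gives $\delta(\xi_0)=0$. By \eqref{delta},
\[
\delta=2cq^2(\xi-\xi_0)+o(\xi-\xi_0),\qquad
\Im\delta'=\frac{2c\mu\cos\theta}{q}\,(\xi-\xi_0)+o(\xi-\xi_0).
\]
Thus $\Im K=\Im\delta>0$ at nearby points, a contradiction. This proves that $\beta>0$.

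It follows that $\delta\ne0$. Since $\Im\delta=-m$, the function $\gamma=\arg\delta\in[-\pi,0]$ is well defined, and $\Im(1/\delta)\ge0$. From \eqref{delta} and the imaginary part of \eqref{lewy} we obtain
\[
q^2\gamma'\ge\mu\Re\frac\zeta K=\frac{\mu\cos\theta}q+m'-2cm\qquad\text{on }[\xi_1,\xi_2].
\]
Integrating, with an integration by parts on the left, gives \eqref{rotation}.
\end{proof}

We now bound the strength of gravity and keep the lower free boundary away from stagnation.

\begin{lemma}\label{lem-mu}
There is an absolute constant $M>1$ such that, if $s=1$, then
\[
\mu<M\qquad\text{and}\qquad\mu q_2^{-3}<M\ \text{ on }[0,n].
\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute.

\textbf{Step 1}. We estimate the variation of $\tau_2$.

The positive and negative parts $\theta^\pm$ are subharmonic and bounded by $\pi$. The function $\theta^-$ vanishes near $\T_2\cap\{\xi\le0\}$, and $\theta^+$ vanishes near $\T_2\cap\{\xi\ge n\}$. On $\T_2\cap\{0<\xi<n\}$, the derivative $\theta_\eta=-\tau_2'$ has the sign of $\theta$. Let $\phi\ge0$ be smooth, compactly supported in $S\cup\T_2$, with $\phi_\eta=0$ on $\T_2$. Green's formula gives
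\[
\int_0^n\phi_2\,(\tau_2')^{\pm}\,d\xi\le\iint_S\theta^\mp\Delta\phi .
\]
Here $\phi$ must be supported in $\{\xi<n\}$ for the upper sign, and in $\{\xi>0\}$ for the lower sign. Therefore
\[
\int_0^4(\tau_2')^+\le C,\qquad \int_I(\tau_2')^-\le C\quad\text{for every unit interval }I\subset[1,n].
\]
For $\xi\in[0,2]$, compare $\tau_2(\xi)$ with the value at a point of $[2,3]$ given by Lemma~\ref{lem-signs}(v). For $\xi\in[2,n]$, use such a point in $[\xi-1,\xi]$. Since $0\le\tau_1(\xi)\le\xi$ for $\xi\ge0$, we get
\begin{equation}\label{bv}
\tau_2\ge-C\ \text{ on }[0,n],\qquad \sup_{[1,4]}|\tau_2|+\int_1^4|\tau_2'|\le C .
\end{equation}

\textbf{Step 2}. We bound $\mu$.

Suppose first that $\theta_2(\xi_0)\le-\pi/4$ for some $\xi_0\in[2,3]$. With $t=\eta+\pi/2$, consider the harmonic function
\[
\theta+\pi\bigl((\xi-\xi_0)^2-t^2\bigr)+7t\qquad\text{in }S\cap\{|\xi-\xi_0|<1\}.
\]
It is nonnegative on the top and the sides of this rectangle. So it attains a negative minimum on $\T_2$, at a point where $\theta\le-\pi/4$ and $\theta_\eta\ge-7$. By \eqref{lower}, $\mu q^{-3}\le7\sqrt2$ there, and \eqref{bv} gives $\mu\le C$.

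Otherwise the penalty vanishes on $[2,3]$, and \eqref{bv} gives $\mu\int_2^3|\sin\theta_2|\le C$. Since $-\Im K$ is a positive harmonic function, Lemma~\ref{lem-max}(iii) and \eqref{repr} give
\[
\int_2^3m\le C|K(2-i\pi/4)|\le C .
\]
Choose $\xi_1\in[2,5/2]$ with $m(\xi_1)\le C$. Then \eqref{rotation} with $\xi_2=3$ yields $\mu\int_{5/2}^3\cos\theta_2\le C$. Hence $\mu\le C$ in this case too. The lemma follows from \eqref{bv}.
\end{proof}

In the remaining estimates we assume that
\begin{equation}\label{Mbound}
\mu\le M,\qquad \mu q_2^{-3}\le M\ \text{ on }[0,sn].
\end{equation}
Constants may now depend on the face, on $g$, and on the prescribed value of $h$ or $Q$.

\begin{lemma}\label{lem-holder}
Assume \eqref{Mbound}. There are constants $C,\kappa>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\xi_0$, the function $\log\zeta-\tau_1(\xi_0)$ has norm at most $C$ in $C^{1/3}(\overline S\cap\{|\xi-\xi_0|\le1\})$. In particular, $C^{-1}q_1\le q\le Cq_1$ in $\overline S$.
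\item On each compact subset of $\overline S$, the $C^1$ norm of $K^2$ is bounded independently of the solution.
\item If $k(\xi)\le\kappa$, then $|K(\xi+i\eta)|\ge q_1(\xi)^2/2$ for all $\eta$, and $|\beta(\xi)-\pi c|+|\beta'(\xi)|\le Ck(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, for $\xi\le-1$,
\begin{equation}\label{L2}
\int_\xi^{\xi+1}q_2^{-2}\le Cq_1(\xi)^{-2},\qquad \int_\xi^{\xi+1}q_2^{-1}\ge C^{-1}q_1(\xi)^{-1}.
\end{equation}
The second inequality follows from Lemma~\ref{lem-signs}(v) and Jensen's inequality. For the first, write
\[
\log\zeta=W_0+W_++W_-,\qquad W_\pm=V[\vartheta\mathbf 1_{\{\pm\sigma>0\}}].
\]
The imaginary part of $W_0=\frac12(\log K-V[b])$ is bounded and equals $-\pi/2$ on $\T_2$. Reflection across $\T_2$, and the formulas \eqref{repr} near $\T_1$, show that $|W_0'|\le C$ in $S$. As $\Re W_0=\tau_1$ on $\T_1$, we get $|\Re W_0-\tau_1|\le C$. On $\T_2\cap\{\xi<0\}$,
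\[
\Re W_+=\frac1\pi\int_0^\infty\frac{\vartheta(\sigma)\,d\sigma}{\sinh(\sigma-\xi)}\ge0 .
\]
Finally, $0\le\Im W_-\le\pi/3$ in $S$. So $G=e^{i\pi/3-2W_-}$ satisfies $|G|\le2\Re G$, and $G$ is bounded on the middle line of $S$. By Lemma~\ref{lem-max}(iii), $\int_\xi^{\xi+1}|G_2|\le C$. This proves \eqref{L2}.

By \eqref{scale} and \eqref{Mbound}, we have $\Lambda\le C$. It follows from \eqref{L2} that $\log(1+\Lambda\ell)$ has bounded $C^{1/2}$ seminorm on the unit intervals of $(-\infty,0]$. By (N2), the same is true of $\Theta(\Lambda\ell)$. Also $|\theta_2(0)-\theta_2(sn)|\le3\pi s/4\le sn$. So the Dirichlet data in \eqref{lower} are bounded in $C^{1/2}(\R\setminus(0,sn))$. The Neumann data of $\theta$ are bounded by $M+2$ on $(0,sn)$ and by $1$ on $\T_1$. Lemma~\ref{lem-mixed} now gives (i).

By \eqref{lewy} and (i), the function $\rho=|K|/q_1^2$ satisfies $|\rho_\eta|\le Ck(1+1/\rho)$, and $\rho=1$ on $\T_1$. Hence $\rho\le1+Ck$, and $\rho\ge1/2$ if $k$ is small. Then (ii) follows from
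\begin{equation}\label{Ksquare}
(K^2)'=4cK^2+2i\mu(K/\zeta-\zeta).
\end{equation}
For small $k$ we have $K'/K=2c+O(k)$ on the vertical segment, which gives (iii).
\end{proof}

\section{The existence of approximate solutions}\label{sec-degree}

In this section we carry out the first stage of the proof.

\begin{theorem}\label{thm-approx}
For every $n\ge5$ and $\varepsilon>0$, there are $\mu>0$ and an admissible solution of $P(n,1,\mu)$ with $c<\varepsilon$.
\end{theorem}

With $C$ and $\kappa$ as in Lemma~\ref{lem-holder}, fix $0<\mu_0\le\min\{1/24,\kappa\}$ such that $C\mu_0<\pi/8$ and $C^3\mu_0<M$. We move $(s,\mu)$ along the path
\[
\mathcal P=\bigl([0,1]\times\{\mu_0\}\bigr)\cup\bigl(\{1\}\times[\mu_0,M]\bigr).
\]
Let $\mathcal S$ be the set of all $(b,\vartheta,s,\mu)$ such that $(s,\mu)\in\mathcal P$ and $(b,\vartheta)$ is an admissible solution of $P(n,s,\mu)$ satisfying \eqref{Mbound}.

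If $\mu=\mu_0$, then $c\ge1/8$ by \eqref{growth}, and $k\le\mu_0$ for $\xi\ge0$. We use Lemmas~\ref{lem-signs}(ii) and~\ref{lem-holder} in this case, and Lemmas~\ref{lem-touch} and~\ref{lem-mu} if $s=1$. Since $\beta$ has the positive limits $\pi$ and $\pi c$, every element of $\mathcal S$ satisfies
\begin{equation}\label{strict}
\inf_\R\beta>0,\qquad \mu q_2^{-3}<M\ \text{ on }[0,sn].
\end{equation}
In the rest of this section, constants may depend on $n$.

\subsection{The fixed point map}

Let $X_n$ be the closed subspace of $X$ consisting of the functions that vanish for $\xi\le-n-1$. For $(b,\vartheta)\in X\times X_n$ with $c>0$, and for $(s,\mu)\in\mathcal P$, we define $\Phi_{s,\mu}(b,\vartheta)=(\hat b,\hat\vartheta)$ as follows. First compute $K$, $\zeta$, $k$, $F$, $\Lambda$ and $\ell$ from $(b,\vartheta)$.

Let $\hat\theta$ be the bounded harmonic function that satisfies $\hat\theta_\eta=-\tau_1'$ on $\T_1$ and the conditions \eqref{lower}, with the right sides evaluated at $\zeta$. It exists by Lemma~\ref{lem-mixed}. Put $\hat\vartheta=\pi/2-\hat\theta_2$. Next let $E=F-kb$, and put
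\begin{equation}\label{bhat}
\hat b(\xi)=a\exp\Bigl(-\int_\xi^\infty k\Bigr)-\int_\xi^\infty\exp\Bigl(-\int_\xi^\sigma k\Bigr)E(\sigma)\,d\sigma .
\end{equation}
Thus $\hat b'=k\hat b+E$. The number $a$ is determined by $\int(\hat b-2\vartheta)e^{-\xi}\,d\xi=0$.

\begin{lemma}\label{lem-map}
The map $\Phi$ takes values in $X\times X_n$ and is continuous in $(b,\vartheta,s,\mu)$. It is compact on bounded sets on which $c$ has a positive lower bound. Its fixed points are the solutions of $P(n,s,\mu)$. The origin is an isolated fixed point of $\Phi_{0,\mu_0}$, with index $1$.
\end{lemma}

\begin{proof}
Consider a bounded set on which $c\ge\varepsilon$. By Lemma~\ref{lem-mixed}, $\hat\vartheta$ is bounded in $C^{1/3}$. It vanishes for $\xi\le-n-1$ and is constant for $\xi\ge n$. So it stays in a compact subset of $X_n$.

By \eqref{ends}, $k$ is comparable to $e^{-3\xi}$ for $\xi\le0$ and to $e^{-3c\xi}$ for $\xi\ge0$, and $|E|\le Ck$. For $\xi\le-n-1$ we have
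\begin{equation}\label{Fwall}
F=\mu q_2^{-3}\bigl(|r_2|^{-2}\sin2b-|r_2|^{-1}\sin b\bigr).
\end{equation}
There $\log|r_2|$ and $\tau_2-\tau_1$ are $O(e^\xi)$, and $b=O(e^{3\xi/2})$. Therefore
\begin{equation}\label{Ebound}
|E|\le Ck\min\{1,e^{5\xi/2}\}.
\end{equation}
Splitting the integral in \eqref{bhat} at $\sigma=\xi+1$, we find that $a$ is well defined and bounded, and that
\[
|\hat b|\le Ce^{5\xi/2},\quad|\hat b'|\le Ce^{-\xi/2}\quad(\xi\le0),\qquad
|\hat b-a|+|\hat b'|\le Ce^{-3\varepsilon\xi}\quad(\xi\ge0).
\]
By interpolation, $\|\hat b\|_{C^{1/4}([\xi,\xi+1])}\le Ce^{7\xi/4}$ for $\xi\le0$. At both ends the decay is faster than that of $\omega$, so $\hat b$ stays in a compact subset of $X$. Continuity follows from compactness and from the uniqueness of $\hat\theta$ and $\hat b$.

If $\hat\vartheta=\vartheta$, then $\hat\theta$ and $\theta$ have the same Dirichlet data on $\T_2$ and the same Neumann data on $\T_1$. So they coincide, and \eqref{lower} holds. The equation $\hat b=b$ is equivalent to \eqref{bode} together with $J=0$. This identifies the fixed points.

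For $s=0$ we have $\hat\vartheta=0$, so the index may be computed on the subspace $\vartheta=0$. On this subspace \eqref{Fwall} holds for all $\xi$. For small $b$, \eqref{ends} then gives \eqref{Ebound} with $C\|b\|^2$ in place of $C$. Hence $\|\hat b\|\le C\|b\|^2$, and the last assertion follows.
\end{proof}

\subsection{Properties of the set $\mathcal S$}

We first prove that admissibility cannot be lost by a small perturbation.

\begin{lemma}\label{lem-open}
The set $\mathcal S$ is relatively open in the set of fixed points of $\Phi$.
\end{lemma}

\begin{proof}
Consider a fixed point close to a given element of $\mathcal S$. By \eqref{strict} and Lemma~\ref{lem-signs}(iii), it satisfies \eqref{Mbound}, $\beta>0$ and $-\pi/2<\theta_2<\pi$. It remains to show that $\vartheta\ge0$ and $b\ge0$.

By \eqref{top}, $\theta_\eta=-\tau_1'<0$ on $\T_1$, so $\sup_S\theta=\sup\theta_2$. If this number exceeded $\pi/2$, it would be attained on $(0,sn)$ at a point where $\theta_\eta\le0$. This contradicts \eqref{lower}. Thus $0\le\vartheta\le\pi$.

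At $b=0$, the right side of \eqref{bode} is a negative multiple of $\sin\vartheta\ge0$. Hence, if $b(\xi_0)\le0$, then $b\le0$ on $[\xi_0,\infty)$, and so $c\ge1$. If the given element of $\mathcal S$ has $s>0$, this is excluded by Lemma~\ref{lem-signs}(iv).

If the given element has $s=0$, it is the origin. By Lemma~\ref{lem-map} we need only consider nearby fixed points with $s>0$. For these, $b$, $\vartheta$ and $\log r$ are uniformly small. Wherever $b\le0$, we therefore have
\[
b'\le\frac{\mu\sin b}{q_2|K_2|}\Bigl(\frac{2\cos b}{|r_2|}-1\Bigr)\le0 .
\]
So, if $b\le0$ somewhere, then $\inf b=b_\infty\le0$. This means $\beta\le\pi c$, whence $\tau_1'\le c$ and $\sin\theta_1\ge0$. This contradicts \eqref{thetainf}.
\end{proof}

The next lemma shows, in particular, that no branch point of $K$ can reach the strip.

\begin{lemma}\label{lem-compact}
For every $\varepsilon>0$, the set $\mathcal S\cap\{c\ge\varepsilon\}$ is compact.
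\end{lemma}

\begin{proof}
This set is closed and consists of fixed points. By Lemma~\ref{lem-map} it suffices to show that it is bounded. Lemma~\ref{lem-holder}(i) bounds $\vartheta$ in $X_n$. We bound $b$ in three steps.

\textbf{Step 1}. We treat the downstream end.

If $\mu=\mu_0$, then $\tau_1'\ge c-\mu_0\ge1/12$ for $\xi\ge0$. If $s=1$, then \eqref{top} gives $-\pi\le\theta_1<0$ for $\xi\ge n+C$, so $\tau_1'\ge c\ge\varepsilon$ there. In both cases $k$ decays exponentially, with uniform constants. By Lemma~\ref{lem-holder}(iii), so do $b-b_\infty$ and $b'$.

\textbf{Step 2}. We treat the upstream end.

For $\xi\le-n-2$ we have $\zeta_2=-iq_2$ and $\arg r_2=b$. Also $|\tau_2'|\le C$, by reflection. Equation \eqref{lewy} becomes
\begin{equation}\label{rode}
r_2'=2(c-\tau_2')r_2+\mu q_2^{-3}(1-1/r_2).
\end{equation}
By \eqref{growth} and Lemma~\ref{lem-holder}(i),
\[
C^{-1}e^{-\xi/2}\le\mu q_2^{-3}\le Ce^{-3\xi}.
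\]
On the circle $|r-1|=1/2$ we have $\Re\bigl((\bar r-1)(1-1/r)\bigr)\ge1/6$. So there is a uniform $\xi_-$ such that, on $(-\infty,\xi_-]$, the disc $|r_2-1|\le1/2$ is invariant in the direction of decreasing $\xi$.

We claim that $r_2$ enters this disc at a uniformly bounded point. The constraint $J=0$ gives $\int be^{-\xi}\le C$. Since $0\le b\le\pi$, we get $\|b\|_{L^2(-\infty,\xi/2)}\le Ce^{\xi/4}$. The function $\log|r_2|$ is the convolution of $b-2\vartheta$ with the principal value of $-1/(\pi\sinh)$, and this convolution is bounded on $L^2(\R)$. Splitting the density at $\xi/2$, we obtain
\[
\|\log r_2\|_{L^2(\xi-1,\xi)}\le Ce^{\xi/4}\qquad\text{for }\xi\le-2n-2 .
\]
This proves the claim.

After decreasing $\xi_-$, we thus have $|r_2-1|\le1/2$ on $(-\infty,\xi_-]$. The imaginary part of \eqref{rode} is
\[
(\Im r_2)'=\bigl(2(c-\tau_2')+\mu q_2^{-3}|r_2|^{-2}\bigr)\Im r_2 .
\]
Hence $b\le C\Im r_2\le C\exp(-e^{-\xi/2}/C)$. By \eqref{Fwall}, also $|b'|\le Ce^{-3\xi}b$.

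\textbf{Step 3}. We bound $|K_2|$ from below on bounded intervals.

Suppose that this fails. A continuous square root of a Lipschitz function on a convex set is $C^{1/2}$, with a controlled norm. So Lemma~\ref{lem-holder} gives a sequence of solutions for which $\log\zeta$ and $K$ converge locally uniformly in $\overline S$, and the limit satisfies $K(w_0)=0$ at some $w_0=\xi_0-i\pi/2$. In the limit, $-\pi\le\arg K\le0$ in $S$, and \eqref{Ksquare} holds with $\mu\ge\mu_0$. Thus
\[
K^2=-2i\mu\zeta(w_0)(w-w_0)+o(w-w_0).
\]
Let $\theta_0=\theta(w_0)$. For a fixed integer $j$, as $\rho\downarrow0$,
\[
2\arg K(w_0+\rho e^{i\alpha})\to\alpha-\frac\pi2-\theta_0+2\pi j\qquad\text{for }0\le\alpha\le\pi .
\]
All these limits lie in $[-2\pi,0]$, and $-\pi/2+1/n\le\theta_0\le\pi/2$. This is possible only if $j=0$ and $\theta_0=\pi/2$.

We claim that $\xi_0\le0$. If $\mu=\mu_0$ along a subsequence, this follows from Lemma~\ref{lem-holder}(iii). Otherwise the limit satisfies the last two conditions of \eqref{lower} with $s=1$. Then $\theta_2<\pi/2$ for $\xi>0$, as in Lemma~\ref{lem-signs}(iii), and the claim follows. Taking $\alpha=\pi$, we now find that $\beta(\xi)\to0$ as $\xi\uparrow\xi_0$. This contradicts the bound $\beta\ge\pi/3$ on the face.

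By Step~3 and \eqref{bode}, $b'$ is uniformly bounded on bounded intervals. Together with Steps~1 and~2, this bounds $b$ in $X$.
\end{proof}

\subsection{Proof of the existence of approximate solutions}

\begin{proof}[Proof of Theorem~\ref{thm-approx}]
Suppose that $c$ has a positive lower bound on $\mathcal S$. By Lemmas~\ref{lem-open} and~\ref{lem-compact}, $\mathcal S$ is then compact and has positive distance from all other fixed points. So it has a bounded open neighborhood $\mathcal U$ in $X\times X_n\times\mathcal P$ whose closure contains no other fixed point, and on which $c$ has a positive lower bound. By homotopy invariance \cite{LS}, the Leray--Schauder degree of $I-\Phi_{s,\mu}$ on the sections of $\mathcal U$ is constant along $\mathcal P$.

At $(0,\mu_0)$, the only element of $\mathcal S$ is the origin, and the degree is $1$ by Lemma~\ref{lem-map}. At $(1,M)$ there is no admissible solution, by Lemma~\ref{lem-mu}, and the degree is $0$. This contradiction shows that $\inf_{\mathcal S}c=0$. Since $c\ge1/8$ when $\mu=\mu_0$, the elements of $\mathcal S$ with small $c$ have $s=1$.
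\end{proof}

\section{The existence of weir flows}\label{sec-limit}

For each $n$, choose an admissible solution of $P(n,1,\mu_n)$ with $c<1/n$. By Lemmas~\ref{lem-signs}, \ref{lem-mu} and~\ref{lem-holder}, along a subsequence $\mu_n\to\mu\in[1/6,M]$, and $\log\zeta$ and $K$ converge locally uniformly in $\overline S$. From now on, all symbols refer to the limit.

The bounds for $\tau_1'$ in \eqref{growth} and the estimates of Lemmas~\ref{lem-signs}(v) and~\ref{lem-holder} remain valid, with $c=0$. So do the inequalities $-\pi\le\theta\le\pi/2$ and $|\theta_2|\le\pi/2$. As $K$ is not constant, \eqref{sign} holds. Equations \eqref{lewy0} and \eqref{face} are satisfied, and \eqref{bern} holds on $\T_1$. For $\xi>0$, the function $\tau_2$ is Lipschitz and
\begin{equation}\label{limlaw}
\tau_2'=-\mu q_2^{-3}\sin\theta_2+\Pi,\qquad 0\le\Pi\le2,\qquad \Pi=0\ \text{ a.e. on }\{\theta_2>-\pi/2\},
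\end{equation}
where $\Pi$ is a weak-$*$ limit of the penalties.

Since $\mu\sin\theta_1=-q_1^3\tau_1'<0$, we have $-\pi<\theta_1<0$. For $\xi\le0$, \eqref{growth} gives $e^\xi\le q_1\le e^{\xi/6}$, so $\sin\theta_1\to0$ as $\xi\to-\infty$. By \eqref{top}, $\liminf_{\xi\to-\infty}\theta_1\ge-\pi/3$. Hence
\begin{equation}\label{upstream}
\theta_1\to0\quad\text{and}\quad q\to0\ \text{ uniformly},\qquad\text{as }\xi\to-\infty .
\end{equation}
We define the pressure by
\[
p=\mu(H-y)-q^2/2,
\]
with the constant $H$ chosen so that $p=0$ on $\T_1$. By \eqref{limlaw}, $p_2'=-q_2^2\Pi\le0$ for $\xi>0$. We must show that $p_2=0$ there. The first step is to identify its limit.

\begin{lemma}\label{lem-pressure}
As $\xi\to+\infty$, we have $q_1\to\infty$ and $p_2\to0$. In particular, $p_2\ge0$ for $\xi\ge0$.
\end{lemma}

\begin{proof}
Suppose that the increasing function $q_1$ is bounded. By Lemma~\ref{lem-holder}(i), the translates $\log\zeta(\cdot+\xi_j)$ with $\xi_j\to+\infty$ are relatively compact. In any limit, $q$ is constant on $\T_1$, and so $\sin\theta=0$ there by \eqref{bern}. The limit of $\zeta$ is thus a real constant. Since $|\theta_2|\le\pi/2$, we conclude that $\theta_2\to0$.

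It follows that, for a large fixed $\xi_1$ and any $\xi_2>\xi_1$, the penalties vanish on $[\xi_1,\xi_2]$ for large $n$. Passing to the limit in \eqref{rotation} gives
\[
\mu\int_{\xi_1}^{\xi_2}\frac{\cos\theta_2-2\pi|\sin\theta_2|}{q_2}\,d\xi\le\pi q_2(\xi_1)^2+m(\xi_1).
\]
The left side tends to infinity with $\xi_2$, a contradiction. Hence $q_1\to\infty$.

Next, $|y_1-y_2|\le C/q_1$, so that $2p_2=q_1^2-q_2^2+o(1)$. Also $q_1^3\le1+3\mu\xi$ for $\xi\ge0$, by \eqref{bern}. Suppose that the monotone function $p_2$ does not tend to zero. Then, for large $\xi$, the difference $\tau_1-\tau_2$ has a fixed sign, and
\[
|\tau_1-\tau_2|\ge C^{-1}q_1^{-2}\ge C^{-1}\xi^{-2/3}.
\]
This is impossible, because $\tau_1-\tau_2$ is the derivative of the bounded function $\int_{-\pi/2}^0\theta\,d\eta$.
\end{proof}

We now remove the penalty. On a curved face the pressure need not be positive, so we use instead a harmonic function built from $K$.

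\begin{lemma}\label{lem-forward}
We have $|\theta|<\pi/2$ in $\overline S\setminus(\T_2\cap\{\xi\le0\})$. Moreover, $\Pi=0$ and $p_2=0$ for $\xi>0$.
\end{lemma}

\begin{proof}
Consider the harmonic function
\[
D=2\mu(H-y)-\Re K .
\]
It vanishes on $\T_1$. By \eqref{lewy0}, it is $C^1$ near each point of $\overline S$ at which $K\ne0$, and
\begin{equation}\label{gradD}
D_\eta+iD_\xi=-\mu\Bigl(\frac1\zeta+\frac\zeta K\Bigr).
\end{equation}

\textbf{Step 1}. We examine $D$ at the two ends.

We have $y<H$ on $\T_1$. The same holds on $\T_2$, by Lemma~\ref{lem-pressure} for $\xi\ge0$, and because $y_2$ increases for $\xi\le0$. As $y=O(e^{|\xi|})$, Lemma~\ref{lem-max} gives $y<H$ in $\overline S$. So $D\ge-|K|$.

Let $\xi\le0$ and $t=\eta+\pi/2$. By \eqref{sign} and the Schwarz--Pick lemma, $|K'|\le2|K|/\sin2t$. On the middle line $|K|\le Cq_1^2$, by \eqref{repr}. Therefore $|K|\le Cq_1^2/t$ for $t\le\pi/4$. Also $|K'|\le C/q_1$ wherever $|K|\ge q_1^2$, by \eqref{lewy0}. For very negative $\xi$, we use the first bound for $t\ge q_1^{3/2}$ and the second for smaller $t$. This gives $|K|\le Cq_1^{1/2}$ for $t\le\pi/4$, while $|K|\le Cq_1^2$ for larger $t$ by \eqref{repr}. Thus $\liminf_{\xi\to-\infty}D\ge0$, uniformly in $\eta$.

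As $\xi\to+\infty$, we have $k\to0$. Lemma~\ref{lem-holder}(iii) and \eqref{gradD} then give $|D|\le C/q_1\to0$.

\textbf{Step 2}. We prove that $D\ge0$.

Otherwise $D$ attains a negative minimum at a point of $\T_2$. There $\Re K>0$, so \eqref{gradD} applies. We have $D_\xi=0$, and $D_\eta>0$ by the Hopf lemma. Hence, for some $\lambda>0$,
\[
\frac1K=-\frac1\zeta\Bigl(\frac1\zeta+\lambda\Bigr).
\]
Since $\cos\theta\ge0$, this gives $|K|<q^2$. It also gives
\[
0\le\Im\frac1K=-\frac{\sin\theta}q\Bigl(\frac{2\cos\theta}q+\lambda\Bigr),
\]
so that $\theta\le0$. The point is therefore not on the face. But then $D=2p_2+q^2-\Re K>0$ by Lemma~\ref{lem-pressure}, a contradiction.

\textbf{Step 3}. We conclude the proof.

On $\T_1$ we have $D_\eta=-2\mu\cos\theta_1/q_1$. By \eqref{upstream}, $D$ is not identically zero, so the Hopf lemma gives $\cos\theta_1>0$. Thus $-\pi/2<\theta_1<0$, and $|\theta|<\pi/2$ in $S$.

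Since $\tau_2$ is Lipschitz on $(0,\infty)$, the function $\theta_\eta=-\tau_\xi$ has the vertical limit $-\tau_2'$ at almost every point of this part of $\T_2$. By \eqref{limlaw}, this limit is negative at almost every point where $\theta_2=-\pi/2$. That is incompatible with $\theta>-\pi/2$ in $S$. So the set $\{\theta_2=-\pi/2\}$ has measure zero, and $\Pi=0$. Then $p_2$ is constant for $\xi>0$, and it vanishes by Lemma~\ref{lem-pressure}.

Now \eqref{bern} holds on $\T_2\cap\{\xi>0\}$, and Schauder estimates show that $\zeta$ is smooth up to this half-line. At a point of it where $\theta=\pm\pi/2$, the sign of $\theta_\eta$ in \eqref{bern} would contradict $|\theta|<\pi/2$ in $S$.
\end{proof}

It remains to describe the falling jet.

\begin{lemma}\label{lem-far}
There is $U_0>0$ such that $\theta\to-\pi/2$ and $u\to U_0$ as $\xi\to+\infty$, uniformly in $\eta$.
\end{lemma}

\begin{proof}
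For $\xi>0$ we have $\frac d{d\xi}\int u\,d\eta=v_2-v_1$ and $(q_i^4)'=-4\mu v_i$. We also have
\[
q_2^2-q_1^2=2\mu(y_1-y_2)=2\mu\int uq^{-2}\,d\eta .
\]
Therefore
\begin{equation}\label{momentum}
\mathcal M=\int_{-\pi/2}^0u\,d\eta+\frac{q_2^4-q_1^4}{4\mu}=\int_{-\pi/2}^0u\Bigl(1+\frac{q_1^2+q_2^2}{2q^2}\Bigr)d\eta
\end{equation}
is independent of $\xi>0$. It is positive by Lemma~\ref{lem-forward}.

Let $\xi_j\to+\infty$. By \eqref{bern}, every limit of the translates $\theta(\cdot+\xi_j)$ is a bounded harmonic function with zero Neumann data, and hence a constant. So $q(\cdot+\xi_j)/q_1(\xi_j)\to1$ locally uniformly in $\overline S$. By \eqref{momentum} and $\theta_1<0$, the constant is $-\pi/2$.

The positive harmonic functions $q_1(\xi_j)\bigl(\theta(\cdot+\xi_j)+\pi/2\bigr)$ have Neumann data tending to zero. By \eqref{momentum}, their integrals over vertical sections tend to $\mathcal M/2$. They therefore converge locally uniformly in $\overline S$, along subsequences, to nonnegative harmonic functions with zero Neumann data. By reflection and Liouville's theorem, each limit is the constant $\mathcal M/\pi$. Thus $u=q\cos\theta\to U_0:=\mathcal M/\pi$.
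\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm-main}]
The map $z$ is $C^1$ in $\overline S$, and $z'=1/\zeta\ne0$. If $w\ne w'$ are not both on $\T_2\cap\{\xi\le0\}$, then Lemma~\ref{lem-forward} gives
\[
\Re\frac{z(w)-z(w')}{w-w'}=\int_0^1\Re z'\bigl(w'+t(w-w')\bigr)\,dt>0 .
\]
On $\T_2\cap\{\xi\le0\}$, the function $y$ is strictly increasing. So $z$ is injective on $\overline S$.

By \eqref{upstream} and (N1), we have $-\pi/12\le\theta\le\pi/2$ for very negative $\xi$. There $\partial_\xi\Re(e^{-i\pi/4}z)\ge1/(2q)$. Hence $|z|\to\infty$ uniformly as $\xi\to-\infty$. Also $x_1\to-\infty$ and $y_1\to H$, by \eqref{upstream}. As $\xi\to+\infty$, we have $y\to-\infty$ uniformly. Moreover $x\to+\infty$ uniformly, because $x_\xi=u/q^2\ge C^{-1}\xi^{-2/3}$. Thus $z$ is proper, and it maps $\overline S$ homeomorphically onto the closed region between $z(\T_1)$ and $z(\T_2)$.

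We now rescale as in \eqref{scale}, and let $\psi$ be the function $Q(1+2\eta/\pi)$ in the physical variables. By \eqref{face}, the part $\xi\le0$ of $\T_2$ is mapped onto $N$. Since $\cos\theta>0$, the rest of $\partial S$ is mapped onto two smooth graphs $\Gamma_1$ and $\Gamma_2$. The continuity of $\log\zeta$ at $-i\pi/2$ gives the smooth fit at the crest. This proves (W1). Since $p_2(0)=0$, we have $\Lambda H=h$, and the vanishing of $p$ on both free boundaries gives (W2). Condition (W3) follows from \eqref{upstream} and Lemma~\ref{lem-far}.

Property (i) follows from $\theta_1<0$, Lemma~\ref{lem-forward} and $\zeta\ne0$.

For (ii), we use the last formula in \eqref{scale}. Lemma~\ref{lem-mu} gives $\mu q_2(0)^{-3}\le M$. By Lemma~\ref{lem-signs}(v) and $|(q_2^3)'|\le3M$, the number $q_2(0)$ is bounded above by an absolute constant. As $\mu\ge1/6$, this gives the lower bound.

For (iii), let $U=(g\Lambda/\mu)^{1/2}U_0$. Then $\psi_y\to U$, and Bernoulli's law gives
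\[
\frac{Y_i'}{\sqrt{2g(h-Y_i)}}\to-\frac1U\qquad\text{as }x\to+\infty .
\]
Integration yields $Y_i(x)/x^2\to-g/(2U^2)$.

Finally, let the face be plane. The function $p$ is superharmonic and nonconstant, and
\[
p_\eta=-\frac{\mu\cos\theta}q-q^2\theta_\xi .
\]
Upstream we have $p\ge-q^2/2\to0$. In $S\cap\{\xi>0\}$, the negative part $p^-$ is subharmonic, grows at most polynomially, and vanishes on both edges. Comparison with a multiple of $e^{-\xi}\cos(\eta+\pi/4)$ shows that it tends to zero. On the face $p_\eta\le0$, so the Hopf lemma excludes a negative minimum there. Hence $p>0$ in $S$. On $\T_2\cap\{\xi>0\}$, the Hopf lemma now gives $p_\eta>0$, and so $\theta_2'<0$. This proves (iv).
\end{proof}

\appendix

\section{Appendix. Harmonic functions in the strip}

We record the standard facts used above.

\begin{lemma}\label{lem-max}
Let $f$ be harmonic in $S$.
\begin{enumerate}[label=\textup{(\roman*)}]
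\item If $f\in C(\overline S)$, $f\le0$ on $\partial S$, and $f\le Ce^{a|\xi|}$ for some $0\le a<2$, then $f\le0$.
\item If $f\in C(\overline S)$ is bounded and $f_\eta\le0$ on $\T_1$, then $\sup_Sf=\sup f_2$.
\item If $f\ge0$, then its boundary values satisfy $\int_\xi^{\xi+1}f_2\le Cf(\xi-i\pi/4)$, with $C$ absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), subtract $\varepsilon\cosh(a'\xi)\cos(a'(\eta+\pi/4))$ with $a<a'<2$. For (ii), subtract $\varepsilon\cosh(\xi/2)\cos(\eta/2)$ and use the Hopf lemma on $\T_1$. In both cases let $\varepsilon\to0$. Part (iii) follows from the Poisson representation of positive harmonic functions.
\end{proof}

\begin{lemma}\label{lem-mixed}
Let $I$ be a bounded open interval, possibly empty. Let $e_1$ on $\R$ and $e_2$ on $I$ be locally H\"older continuous and bounded by $A$. Let $d$ have norm at most $A$ in $C^{1/2}(\R\setminus I)$. There is a unique bounded harmonic function $f\in C(\overline S)$ with
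\[
f_\eta=e_1\ \text{ on }\T_1,\qquad f_\eta=e_2\ \text{ on }\T_2\cap\{\xi\in I\},\qquad f_2=d\ \text{ on }\R\setminus I .
\]
It satisfies $|f|\le C_IA$, where $C_I$ depends only on an upper bound for the length of $I$. If $|f|\le A$, then $f$ and its harmonic conjugate have $C^{1/3}$ seminorm at most $CA$ on each set $\overline S\cap\{|\xi-\xi_0|\le1\}$, with $C$ absolute.
\end{lemma}

\begin{proof}
Write $I=(\xi_I-\rho,\xi_I+\rho)$. For a large constant $C_I$, the function
\[
A\Bigl(1-\eta-\frac\pi2\Bigr)+C_IA\,\Im\sqrt{(w+i\pi/2-\xi_I)^2-\rho^2}
\]
is a bounded supersolution, where the root lies in the upper half-plane. Its negative is a subsolution. Perron's method gives existence and the bound for $|f|$. The barrier used for Lemma~\ref{lem-max}(ii) shows that the difference of two bounded solutions has its extreme values on $\T_2$. The Hopf lemma then gives uniqueness.

For the H\"older estimate, work in a half-disc of radius $1$ centered on $\partial S$. Subtract the logarithmic potential of the Neumann data, which has $C^{1/2}$ norm at most $CA$, and reflect evenly. The result is harmonic in a disc with at most two slits, each reaching the circle. Its values on the slits are bounded in $C^{1/2}$. Beurling's projection theorem \cite[Chapter~III]{GM} gives a modulus of continuity $CA|w-w_0|^{1/3}$ at each point $w_0$ of a slit in the concentric disc of radius $3/4$. Interior estimates then give
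\[
|\nabla f(w)|\le CA\operatorname{dist}(w,\partial S)^{-2/3}.
\]
Integrating this bound proves the assertion for $f$ and for its conjugate.
\end{proof}

\end{document}
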